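\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\renewenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ $\Box$\par\medskip}
\newcommand{\sn}{\mathfrak{S}_n}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathrm{Prob}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\erf}{\operatorname{erf}}

\begin{document}
\begin{center}
{\Large\bf The Cutoff Window and Limit Profiles}\\[.05in]
{\Large\bf of Generalized Riffle Shuffles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}

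Let $x=(x_a)$ be a probability distribution on a finite totally ordered
alphabet. Draw $n$ letters independently from $x$ and rank them from smallest
to largest, breaking ties from left to right. The ranks form a permutation
$w\in\sn$, whose law is the \emph{QS$(x)$-distribution} of Stanley \cite{st}.
His main theorem \cite[Thm.~2.1]{st} is the formula
\begin{equation}\label{eq:st}
 \pr(w)=L_{\co(w^{-1})}(x),
\end{equation}
where $L$ denotes a fundamental quasisymmetric function and $\co(\sigma)$ lists
the lengths of the maximal increasing runs of $\sigma$.

Fix $p=(p_1,\dots,p_q)$, with $q\ge2$, $p_i>0$ and $\sum p_i=1$. Then QS$(p)$ is
the riffle shuffle in which the deck is cut into $q$ packets of multinomial
sizes \cite{dfp}. By \cite[Thm.~2.4]{st}, $K$ such shuffles have the law
QS$(p^K)$. Here $p^K$ gives weight $p_a=p_{a_1}\cdots p_{a_K}$ to the word $a$,
and words are ordered lexicographically. Let $d_n(K)$ be the total variation
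distance between this law and the uniform one. Formula (\ref{eq:st}) is exact,
but it does not display the size of $n!\,\pr(w)$ for a typical $w$, which is what
decides $d_n(K)$. Our object is to find this size. Define
\[
 \phi=\sum p_i^2,\qquad \sum p_i^{\theta}=\phi^2,\qquad \gamma=\frac{3+\theta}2,
 \qquad P=\max p_i,\qquad \rho=\frac{P^\gamma}{\phi^2}.
\]
We have $3\le\theta<4$, with $\theta=3$ only for uniform $p$, in which case
$\rho=1/q$.

For uniform $p$, Bayer and Diaconis \cite{bd} showed that $d_n(K)$ falls from $1$
to $0$ within $O(1)$ steps of $\frac32\log_qn$, and they found the shape of the
fall, or \emph{limit profile}. For other $p$, Lalley \cite{la} obtained lower
bounds, and Sellke \cite{se} proved his conjecture that the fall occurs at
\[
 K=\max\left\{\frac{\gamma}{2\log(1/\phi)},\ \frac1{\log(1/P)}\right\}\log n+o(\log n).
\]
The first entry is the larger when $\rho<1$. Sellke, Shi, and Wang \cite{ssw}
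extended this first-order result to cuts that are not multinomial, which we do not
consider. Finer results are known for the separation and $\ell^\infty$ distances
\cite{ads}\cite{fn}, which fall later, and for shelf shuffles \cite{tr}. We know of
no earlier improvement of the term $o(\log n)$ for nonuniform $p$. We will reduce
it to $O(1)$ for every $p$. In some cases new terms then appear.

\begin{example}
The shuffles $p=(0.8,0.1,0.1)$ and $p=(0.1,0.8,0.1)$ have the same eigenvalues
\cite[Thm.~2.2]{st}. Both have $\rho>1$, since $0.8^{7/2}>0.66^2$. By
Theorem~\ref{window}, their mixing times are respectively
\[
 \frac{\log n}{\log(5/4)}+O(1)\qquad\text{and}\qquad
 \frac{\log n-3\log\log\log n}{\log(5/4)}+O(1).
\]
\end{example}

Section~\ref{sec2} turns (\ref{eq:st}) into an almost orthogonal expansion, valid
for all $x$. Section~\ref{sec3} uses it to find the mixing time of every $p$ up to
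a bounded number of steps. Section~\ref{sec4} finds the limit profile for every
$p$ with $\rho<1$, and for every $p$ whose largest entry is unique and comes first
or last. This covers all shuffles with two packets. For $\rho<1$ we show that
$n!\,L_{\co(w^{-1})}(p^K)$, with $w$ uniform, converges in law to the partition
function of a continuum directed polymer. The other two profiles are Gaussian
($\rho=1$) and discrete ($\rho>1$). The profile in the remaining cases, which all
have $q\geq3$, is not determined here.

\section{An expansion of the QS-distribution}\label{sec2}

In this section $x$ is arbitrary, with all $x_a>0$. The letters $C$ and $c$ denote
positive constants that may change from line to line. From Section~\ref{sec3} on
they may depend on $p$.

Divide $[0,n)$ into consecutive \emph{cells} $[t_a,t_a^+)$ of lengths $y_a=nx_a$,
and put $m=\max y_a$. Throw $n$ independent uniform points into $[0,n)$, and let
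$N_a$ of them fall in cell $a$. The nonzero $N_a$ cut $\{1,\dots,n\}$ into
consecutive \emph{blocks}. Let $\xi_1,\xi_2,\dots$ be independent and uniform on
$[0,1]$, and let $\sigma\in\sn$ record the relative order of $\xi_1,\dots,\xi_n$.
Put
\[
 f=n!\,L_{\co(\sigma)}(x),\qquad d=\tfrac12\E|f-1|.
\]
By (\ref{eq:st}), $d$ is the distance of QS$(x)$ from uniform. For an interval $B$
of integers, let $f_B=|B|!$ if $\xi$ increases on $B$, and $f_B=0$ otherwise.
Expanding $L$ into monomials shows that $f$ is the average of $\prod_Bf_B$ over
the random blocks. So $f$ is the density of the sequence obtained by sorting $\xi$
within each block, a description due to Lalley \cite[Lemma~3]{la}.

A \emph{marking} $S=(k_0,v_1,k_1,\dots,v_r,k_r)$ is a sequence of integers
$k_j\ge0$ and $v_j\ge2$ with sum $n$. It encodes disjoint intervals
$B_1<\dots<B_r$ of sizes $v_j$, with $k_0,\dots,k_r$ integers before, between, and
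after them. Put $|S|=\sum v_j$ and $\chi_S=\prod_j(f_{B_j}-1)$. For the single
interval $\{i,i+1\}$ we write $\chi_i$, which is $1$ at an ascent and $-1$ at a
descent. Given cells $\ba=(a_1<\dots<a_r)$, let $\pr(S,\ba)$ be the probability
that $B_j$ is the block of $a_j$ for all $j$. Let $g_0,\dots,g_r$ be the lengths of
the gaps that these cells leave in $[0,n)$, and let $\pi_s(k)=e^{-s}s^k/k!$.
Multiplying out $\prod_B(1+(f_B-1))$ gives
\begin{equation}\label{eq:exp}
 f=\sum_{S,\ba}\pr(S,\ba)\,\chi_S,\qquad
 \pr(S,\ba)=\frac1{\pi_n(n)}\prod_{j=0}^r\pi_{g_j}(k_j)\prod_{j=1}^r\pi_{y_{a_j}}(v_j).
\end{equation}
The term with $r=0$ is $1$. Stirling's formula and $\log u\le2(\sqrt u-1)$ give
\begin{equation}\label{eq:poi}
 \pi_s(k)\le(k+1)^{-1/2}e^{-(\sqrt s-\sqrt k)^2},\qquad \pi_n(n)\ge1/(e\sqrt n).
\end{equation}
Norms of random variables are $L^2$ norms unless we say otherwise.

\begin{lemma}\label{orth}
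For real numbers $c_S$ we have
$\|\sum c_S\chi_S\|^2\le\sum c_S^2\prod_j5^{v_j}v_j!$.
\end{lemma}
\begin{proof}
Write $S\sim S'$ if every interval of each marking meets an interval of the other.
If this fails, then $\E\chi_S\chi_{S'}=0$ by independence. When $S'\sim S$, each
interval of $S'$ contains one of the $|S|$ integers covered by $S$. Hence
\[
 \sum_{S'\sim S}2^{-|S'|}\le\Bigl(1+\sum_{v\ge2}v2^{-v}\Bigr)^{|S|}=(5/2)^{|S|}.
\]
Put $u_S=|c_S|\,\|\chi_S\|$, and note that $\|\chi_S\|^2\le\prod v_j!$. Now sum
$2u_Su_{S'}\le2^{|S|-|S'|}u_S^2+2^{|S'|-|S|}u_{S'}^2$ over the pairs $S\sim S'$.
\end{proof}

Let $\omega_v=(40^vv!)^{1/2}$. For a nonnegative function $F$ on the endpoints of
the cells, and $t\in[0,n]$, define
\[
 (TF)(t)^2=\sum_{k\ge0}\sum_{v\ge2}\Bigl(\omega_v\sum_{b:\,t_b\ge t}
   \pi_{t_b-t}(k)\,\pi_{y_b}(v)\,F(t_b^+)\Bigr)^2,\qquad TF\geq 0.
\]
We call the term $b$ a \emph{step} from $t$ of length $t_b-t$. The operator $T$ is
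monotone and sublinear. The equation $\Phi=1+T\Phi$ defines $\Phi$ recursively from
right to left. Let $T'$ and $\Phi'$ be the same objects for the reversed order of
the cells. All of our upper bounds rest on the following result. Sellke \cite{se}
also combines a second moment bound with forward and backward explorations.

\begin{theorem}\label{main}
Let $R\ge2$. The sum of any collection of terms of \eqref{eq:exp} with $|S|\ge R$
has norm at most $e\,2^{-R}(\Phi(0)\Phi'(0)-1)$. In particular,
$d\le\Phi(0)\Phi'(0)-1$.
\end{theorem}
\begin{proof}
Given $S$, let $j$ be the first index at which $k_j$ is largest. Then
$n+1\le(k_j+1)(|S|+1)\le(k_j+1)2^{|S|}$, so by (\ref{eq:poi}),
\begin{equation}\label{eq:drop}
 \pi_{g_j}(k_j)/\pi_n(n)\le e\,2^{|S|/2}e^{-(\sqrt{g_j}-\sqrt{k_j})^2}.
\end{equation}
Discard this factor of $\pr(S,\ba)$, and with it the condition $a_j<a_{j+1}$. What
remains is the product of a \emph{forward chain} of steps from $0$ through
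$a_1,\dots,a_j$ and a \emph{backward chain} from $n$ through $a_r,\dots,a_{j+1}$.
The types $(k_0,v_1,\dots,k_{j-1},v_j)$ and $(k_r,v_r,\dots,k_{j+1},v_{j+1})$ of the
two chains determine $S$.

Consider forward chains from any point $t$. Multiply each by $\prod\omega_{v_i}$,
sum over the cells, and take the $\ell^2$ norm over the types. By Minkowski's
inequality and induction, this norm is at most $(T^j1)(t)$ for the chains with $j$
steps. In the same way it is at most $\Phi(t)$ for all chains together, and at most
$(T\Phi)(t)=\Phi(t)-1$ for the nonempty ones. The pairs of chains that are not both
empty therefore have norm at most $\Phi(0)\Phi'(0)-1$. Since $40=5\cdot2\cdot4$,
Lemma~\ref{orth} and (\ref{eq:drop}) finish the proof.
\end{proof}

\textsc{Note.} The proof bounds the terms with a given $r$ by a sum of products
$(T^j1)(0)\,(T'^{\,r-j}1)(0)$. If we keep only the terms in which a given step
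satisfies some condition, then the corresponding factor $T$ or $T'$ may be
restricted by that condition. We use this freely.

\medskip
Call $W_h=[h^2,(h+1)^2)$, for $h=0,1,\dots$, the $h$th \emph{window}.

\begin{lemma}\label{win}
Let $M_h$ be the sum of $y_b^2F(t_b^+)$ over the cells with $t_b-t\in W_h$. Then
\[
 (TF)(t)^2\le Ce^{40m^2}\sum_h\frac{M_h^2}{h+1}.
\]
Restricting $T$ to $v\ge3$ gains a factor $m^2$ on the right. Restricting it to
$|\sqrt{t_b-t}-\sqrt k|\ge R$ gains a factor $e^{-R^2}$.
\end{lemma}
\begin{proof}
Use $\pi_{y_b}(v)\le y_b^2m^{v-2}/v!$ and sum over $v$. If $s\in W_h$ and
$k\in W_j$, then (\ref{eq:poi}) gives
$\pi_s(k)\le C(j+1)^{-1}e^{-|h-j|}e^{-(\sqrt s-\sqrt k)^2/2}$. There are $2j+1$
integers in $W_j$, and by the Cauchy--Schwarz inequality
$\sum_j(j+1)^{-1}(\sum_hM_he^{-|h-j|})^2\le C\sum_hM_h^2/(h+1)$.
\end{proof}

A \emph{segment} is a set $I$ of consecutive cells. Let $\Phi(I)$ be the value of
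$\Phi$ at the left end of $I$ when all other cells are ignored. It depends only on
the sequence of lengths in $I$.

\begin{lemma}\label{sub}
If the segment $J$ directly follows $I$, then $\Phi(I\cup J)\le\Phi(I)\Phi(J)$.
\end{lemma}
\begin{proof}
Induct on the number of cells in $I$, and write $\Phi(I\cup J)=1+T\Phi$. By
induction, the steps into $I$ contribute at most $(\Phi(I)-1)\Phi(J)$. The steps
into $J$ give the array that defines $\Phi(J)-1$, convolved in $k$ with a Poisson
distribution. Convolution does not increase its norm.
\end{proof}

We also need two lower bounds. The first is a weighted form of Lalley's count of
ascents in ``cold spots'' \cite{la}. Both use the negative association of
multinomial counts \cite{jp}: nonnegative increasing functions of disjoint sets of
counts satisfy $\E\prod F_i\le\prod\E F_i$.

\begin{lemma}\label{low1}
Let $\bar M_h=\sum_{t_b\in W_h}\min(y_b,1)^2$ and $\Delta=\sum_h\bar M_h^2/(h+1)$.
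Then $d\to1$ as $\Delta\to\infty$, uniformly in $n$ and $x$.
\end{lemma}
\begin{proof}
Put $c_h=\bar M_h/(h+1)$ and $c(i)=\sum_hc_he^{-|\sqrt i-h|/100}$. Then
$\sum c(i)^2\le C\Delta$, and consecutive values $c(i)$ differ by a factor of at most
$e^{0.01}$. For unsorted $\xi$, the statistic $Y=\sum c(i)\chi_i$ has mean $0$ and
variance at most $C\Delta$.

Now sort $\xi$ within the blocks, and condition on the blocks. Inside a block we have
$\chi_i=1$. The other $\chi_i$ form a $1$-dependent sequence, so the variance of $Y$
is again at most $C\Delta$. Between blocks of sizes $v$ and $v'$,
\[
 \E\chi_i=2\binom{v+v'}v^{-1}-1\ge-\lambda_v-\lambda_{v'},\qquad
 \lambda_v=\frac{v-1}{v+1}.
\]
(This is an equality if $v$ or $v'$ is $1$, and trivial if
$\lambda_v+\lambda_{v'}\ge1$. The cases $(2,2)$, $(2,3)$, $(2,4)$ are checked
directly.) So a block $\{i,\dots,i+v-1\}$ with $v\ge2$ contributes at least
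\[
 c(i)+\dots+c(i+v-2)-1.02\,\lambda_v\bigl(c(i)+c(i+v-2)\bigr)\ge c(i)/4.
\]
Let $i_b$ be one more than the number of points left of the cell $b$. We have shown
that the conditional mean of $Y$ is at least $\frac14\sum_{N_b\ge2}c(i_b)$.

Define $h(b)$ by $t_b\in W_{h(b)}$, and put $X=\sum_{N_b\ge2}c_{h(b)}$. Since
$\pr(N_b\ge2)\asymp\min(y_b,1)^2$, we have $\E X\asymp\Delta$ and
$\operatorname{Var}X\le C\Delta\max c_h\le C\Delta^{3/2}$. Chebyshev's inequality
gives
\[
 \pr\bigl(N_b\ge2,\ |\sqrt{i_b}-h(b)|>A\bigr)\le C\min(y_b,1)^2/A^2.
\]
(For $y_b<1$, first choose two points that fall in $b$.) Hence the conditional mean
of $Y$ is at least $ce^{-A}\Delta$ with probability $1-O(A^{-2}+\Delta^{-1/2})$. For
large $\Delta$ this far exceeds $\sqrt\Delta$, so $Y$ separates the two laws.
\end{proof}

\begin{lemma}\label{low2}
There is a constant $y_0$ with the following property. Suppose that $y\ge y_0$, and
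that there are $N\ge\log n$ cells $b_1<\dots<b_N$ of length at least $y$ with
$\sum_j\log(2+t_{b_{j+1}}-t_{b_j})\le Ny$. Then $d\to1$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Put $v=\lfloor y/2\rfloor$ and $i_j=i_{b_j}$. By negative association and the
inequalities of Markov and Chebyshev, two things hold with probability $1-o(1)$.
First, $\prod_j(2+i_{j+1}-i_j)\le e^{2Ny}$. Second, at least $N/2$ of the cells
receive $v$ or more points, so the sorted sequence has disjoint increasing runs of
length $v$ starting at $N/2$ or more of the $i_j$. Since $\sum_{i\ge2}i^{-2}<1$, at
most $(n+1)e^{4Ny}$ sequences $(i_j)$ satisfy the first condition. The unsorted
sequence therefore has such runs, for some such $(i_j)$, with probability at most
$(n+1)e^{4Ny}2^N(v!)^{-N/2}$. This is at most $e^{-N}$ if $y_0$ is large.
\end{proof}

\section{The cutoff window}\label{sec3}

Call the letter $i$ \emph{heavy} if $p_i=P$, and \emph{light} otherwise. Say that $p$
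is \emph{end-heavy} if $1$ or $q$ is heavy. Let $P'$ be the second largest entry of
$p$, counted with multiplicity, and put $\kappa=\log_2(P/P')$. Define
\[
 \tau_n=\begin{cases}
  \dfrac{\gamma\log n}{2\log(1/\phi)}&
    \text{if $\rho<1$, or if $\rho=1$ and $p$ is not end-heavy,}\\[2.5ex]
  \dfrac{\gamma\log n+\log\log n}{2\log(1/\phi)}&
    \text{if $\rho=1$ and $p$ is end-heavy,}\\[2.5ex]
  \dfrac{\log n}{\log(1/P)}&\text{if $\rho>1$ and $p$ is end-heavy,}\\[2.5ex]
  \dfrac{\log n-\kappa\log\log\log n}{\log(1/P)}&
    \text{if $\rho>1$ and $p$ is not end-heavy.}
 \end{cases}
\]

\begin{theorem}\label{window}
For every $p$ and every $\eps>0$ there is a constant $D$ such that for all large $n$,
\[
 d_n(K)\ge1-\eps\ \text{ if }K\le\tau_n-D,\qquad
 d_n(K)\le\eps\ \text{ if }K\ge\tau_n+D.
\]
If $\rho>1$ and $p$ is not end-heavy, then $D$ can be chosen independently of $\eps$.
\end{theorem}

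From now on $x=p^K$, so $m=nP^K$. Reversing $p$ does not change $d_n(K)$, and each
estimate below for $T$ and $\Phi$ has a mirror image for $T'$ and $\Phi'$. We write
$C_m$ for any bound of the form $e^{C(1+m^2)}$.

A word $u$ with $|u|\le K$ also denotes its \emph{cylinder}, the segment of cells with
prefix $u$. It has length $np_u$ and \emph{height} $K-|u|$, and it is a copy of the
whole system with $(n,K)$ replaced by $(np_u,K-|u|)$. For this reason we allow real
$n>0$ in the estimates of $T$ and $\Phi$. Put
\[
 V_u=(np_u)^\gamma\phi^{2(K-|u|)},\qquad V=n^\gamma\phi^{2K}=m^\gamma\rho^{-K}.
\]
Then $V_{ui}=V_up_i^\gamma/\phi^2\le\rho V_u$. We use two probability distributions on
the letters, extended multiplicatively to words:
\[
 \mu_i=p_i^2/\phi,\qquad \nu_i=p_i^\theta/\phi^2.
\]
The \emph{scale} of a step of length $s\in W_h$, and of $h$ itself, is the number
$\ell\in\{1,4,16,\dots\}$ with $\ell\le(h+1)^2<4\ell$. For $s\geq 1$, let $\cU(s)$
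consist of the minimal words $u$ such that $np_u\le s$ or $|u|=K$. Their cylinders
partition the cells. Their lengths are at most $(1+m)s$, and at least $cs$ unless
$n\le s$.

\begin{lemma}\label{scale}
Let $u$ be a word and $\ell$ a scale. Form the $M_h$ of Lemma~\ref{win} from the cells
in $u$ only. Then
\[
 \sum_{h\text{ of scale }\ell}\frac{M_h^2}{h+1}\le
 C_mV_u\Bigl(\frac{np_u}\ell\Bigr)^{(\theta-3)/2}\,\E F(t_b^+)^2.
\]
Here the random cell $b$ extends $u$ one letter at a time, using $\nu$ while the current
cylinder is longer than $\sqrt\ell$, and $\mu$ afterwards.
\end{lemma}
\begin{proof}
Let $u'$ range over the minimal extensions of $u$ with $np_{u'}\le\sqrt\ell$ or
$|u'|=K$. A window of scale $\ell$ has length less than $4\sqrt\ell$, so its translate
by $t$ meets $O(1)$ of these cylinders. Thus
$\sum M_h^2\le C\sum_{u'}(\sum_{b\in u'}y_b^2F(t_b^+))^2$. We have
\begin{equation}\label{eq:mass}
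 \Bigl(\sum_{b\in u'}y_b^2\Bigr)^2=(np_{u'})^4\phi^{2(K-|u'|)}
 =(np_{u'})^{4-\theta}\,(np_u)^\theta\phi^{2(K-|u|)}\,\frac{\nu_{u'}}{\nu_u}.
\end{equation}
Inside $u'$ the weights $y_b^2$ are proportional to $\mu_b$. Apply the Cauchy--Schwarz
inequality there, use $np_{u'}\le(1+m)\sqrt\ell$, and divide by $\sqrt\ell$.
\end{proof}

The steps of scale $\ell$ from $t$ land in $O(1)$ cylinders of $\cU(\ell)$. Let
$V(t,\ell)$ be the largest $V_u$ among these. If $T_J$ denotes the restriction of $T$ to
a set $J$ of scales, then Lemmas~\ref{win} and~\ref{scale} give
\begin{equation}\label{eq:kato}
 (T_J1)(t)^2\le C_m\sum_{\ell\in J}V(t,\ell),\qquad
 V(t,\ell)\le\begin{cases}C_mV(\ell/n)^\delta&\text{if }\rho<1,\\
  V&\text{if }\rho=1,\\ C_mm^\gamma\ell^{-\delta}&\text{if }\rho>1,\end{cases}
\end{equation}
for some $\delta=\delta(p)>0$. Indeed, for $\rho<1$ we have
$V_u\le V\rho^{|u|}\le Vp_u^\delta$, where $(\min p_i)^\delta=\rho$. For $\rho>1$ we have
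$V_u\le m^\gamma\rho^{|u|-K}\le m^\gamma\min(1,m/(np_u))^\delta$, where $P^{-\delta}=\rho$.

Next let $t$ be the left end of a cylinder $z$, and restrict $T$ to $z$. The steps of
scale $\ell$ all land in $z1^j$, where $j\le K-|z|$ is largest subject to
$np_zp_1^j\ge4\ell$, and $j=0$ if there is no such $j$. This cylinder has length at most
$C(1+m)\ell$, and each $j$ arises from at most $C_m$ scales. Hence
\begin{equation}\label{eq:end}
 (TF)(t)^2\le C_m\sum_{j=0}^{K-|z|}V_{z1^j}\cdot\max\E F(t_b^+)^2,
\end{equation}
where the maximum is over the random cells of Lemma~\ref{scale} with $u=z1^j$ for some
$j$. In particular, if $\rho>1$ and the letter $1$ is light, then
\begin{equation}\label{eq:light}
 (T1)(0)^2\le C_m\sum_j m^\gamma\rho^{j-K}(p_1/P)^{\gamma j}\le C_me^{-cK}.
\end{equation}

We now bound $\Phi$ in two situations where $T1$ need not be uniformly small.

\begin{lemma}\label{crit}
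Let $\rho=1$, and let the letter $1$ be light. If $V$ is small enough, then
$\Phi(z)\le1+C_0\sqrt{V_z}$ for every cylinder $z$, where $C_0$ depends only on $p$.
\end{lemma}
\begin{proof}
We may assume $m=V^{1/\gamma}\le1$. Induct on the height of $z$. For a cell $b$ in $z$, let
$b|i$ be its prefix of length $i$. The cells of $z$ after $b$ form at most $q$ cylinders of
the form $(b|i)j$ for each $|z|\le i<K$. Let $n_i$ count the light letters of $b$ in the
positions $|z|+1,\dots,i$. Then $V_{b|i}\le V\lambda^{2n_i}$ for a constant $\lambda<1$. By
Lemma~\ref{sub} and induction, the value $F(t_b^+)$ of $\Phi$ on the rest of $z$ is at most
$\exp(qC_0\sqrt V\,X)$, where $X=\sum_i\lambda^{n_i}$.

In a random cell of (\ref{eq:end}), each letter after $z$ is light with conditional
probability at least $c>0$. Hence $X=\sum_{g\ge0}\lambda^gG_g$, where the variables
$G_g=\#\{i:n_i=g\}$ have uniformly geometric tails. By H\"older's inequality,
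$\E e^{\eta X}\le2$ for some $\eta=\eta(p)>0$. Suppose that $2qC_0\sqrt V\le\eta$. Since
$p_1^\gamma<\phi^2$, we have $\sum_jV_{z1^j}\le CV_z$. So (\ref{eq:end}) gives
$\Phi(z)\le1+C_1\sqrt{V_z}$, with $C_1$ independent of $C_0$. Take $C_0=C_1$.
\end{proof}

\begin{lemma}\label{double}
Let $\rho>1$, and suppose that there is only one heavy letter. Let $A(m)$ be the supremum of
$\log\Phi(I)$ over all segments $I$ of all systems with $nP^K\le m$. Then
$A(m)\le\exp\bigl(C(1+m)^{1/\kappa}\bigr)$.
\end{lemma}
\begin{proof}
By (\ref{eq:kato}) there is $m_0>0$ such that $T1\le1/2$, and so $\Phi\le2$, whenever
$nP^K\le m_0$. Now let $nP^K=m\ge m_0$, put $m'=mP'/P=2^{-\kappa}m$, and denote the heavy
letter by $*$. The cells other than $*^K$ are partitioned by the \emph{side cylinders} $*^ji$
with $i\ne*$. There are $q-1$ of these of each height, and their cells have length at most
$m'$.

We claim that a side cylinder $z$ of height $h$ contains a cell whose left endpoint $t(z)$
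satisfies
\begin{equation}\label{eq:cut}
 (T1)(t(z))\le C_me^{-ch}.
\end{equation}
For bounded $h$, any cell will do by (\ref{eq:kato}). Otherwise put $s=(P/\phi)^{h/2}$, noting
that $P^2\le\phi<P$. The length of $z$ is at least $cmP^{-h}\ge2(m+s)$, and
$\sum_{b\in z}y_b^2\le np_z\cdot ms^{-2}$. So $z$ contains an interval of length $m+s$ whose
cells, counted by their left endpoints, have $\sum y_b^2\le2(m+s)ms^{-2}$. Let $t(z)$ be the
first left endpoint in that interval. The steps from $t(z)$ shorter than $s$ contribute at most
$C_m/s$ by Lemma~\ref{win}. The longer ones contribute at most $C_ms^{-\delta/2}$ by
(\ref{eq:kato}). This proves (\ref{eq:cut}).

Cut a given segment $I$ at all the points $t(z)$ and at both ends of $*^K$. The piece $*^K$, if
present, has $\Phi\le C_m$. Every other piece lies within two adjacent side cylinders, so it and
all its subsegments have $\log\Phi\le2A(m')$. All but two of these other pieces begin at some
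$t(z)$. By (\ref{eq:cut}) and $\Phi=1+T\Phi$, such a piece also has
$\log\Phi\le C_me^{2A(m')-ch}$. Lemma~\ref{sub} now gives
\[
 \log\Phi(I)\le\log C_m+4A(m')+q\sum_{h\ge0}\min\bigl(2A(m'),\,C_me^{2A(m')-ch}\bigr)
 \le C\bigl(1+m^2+A(m')\bigr)^2.
\]
As $A$ is nondecreasing, the last expression bounds $A(m)$. For a large enough constant $C'$,
the function $B(m)=C'(1+m^2+A(m))$ therefore satisfies $B(m)\le B(2^{-\kappa}m)^2$ for
$m\ge m_0$. Iterate this $\lceil\kappa^{-1}\log_2(m/m_0)\rceil$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{window}]
Since $d_n(K)$ is nonincreasing in $K$, we need only consider $K=\lceil\tau_n+D\rceil$ and
$K=\lfloor\tau_n-D\rfloor$. In the four cases defining $\tau_n$, let $Q$ be respectively $V$,
$KV$, $m$, and $m/(\log\log n)^\kappa$. Taking $D$ large makes $Q$ as small as we like at the
first value of $K$, and as large as we like at the second.

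\emph{Upper bound.} If $T1\le\eta<1$ everywhere, then $\Phi\le1/(1-\eta)$. For small $Q$,
(\ref{eq:kato}) gives $(T1)^2\le CV$ if $\rho<1$, and $(T1)^2\le CKV$ if $\rho=1$. It gives
$(T1)^2\le Cm^\gamma$ if $\rho>1$ and $m\leq 1$. By Theorem~\ref{main}, this settles the case
$\rho<1$ and both end-heavy cases. Lemma~\ref{crit} settles the other case with $\rho=1$.

Suppose that $\rho>1$ and $p$ is not end-heavy. By (\ref{eq:light}),
$\Phi(0)-1\le C_me^{-cK}\max\Phi$. Let $Q$ be at most a small constant depending only on $p$. If
$\kappa=0$, then $m=Q$ and $\Phi\le2$. If $\kappa>0$, then Lemma~\ref{double} gives
$\log\Phi\le\sqrt{\log n}$, while $\log C_m=o(\log n)$. Either way $\Phi(0)\to1$, and likewise
$\Phi'(0)\to1$. Hence $d_n(K)\to0$.

\emph{Lower bound for $\rho\le1$.} Let $z=1^j2$ have length $s\ge1$, and suppose first that
$m\le1$. The cells of $z$ start in windows $W_h$ with $h+1\asymp\sqrt s$. Divide $z$ into
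cylinders $u'\in\cU(\sqrt s)$. The cells of each $u'$ start in $O(1)$ windows, and
$np_{u'}\ge c\sqrt s$. By (\ref{eq:mass}), $z$ contributes at least $cV_z$ to the sum $\Delta$ of
Lemma~\ref{low1}. The contributions of different $j$ may be added.

If $\rho<1$, then $m\to0$, and $j=0$ gives $\Delta\ge cV$. If $\rho=1$ and $p_1=P$, then again
$m\to0$, and at least $cK$ values of $j$ give $\Delta\ge cKV$. If $\rho=1$ and $p$ is not
end-heavy, then $m$ is bounded but may exceed $1$. Take $j=0$, so that each $u'$ has height
$h\ge c\log n$. The mean length of a $\mu$-random cell of $u'$ is at most
$m(\sum p_i^3/(\phi P))^h=o(1)$. So cells longer than $1$ carry a vanishing share of
$\sum_{b\in u'}y_b^2$, and still $\Delta\ge cV$. In each case Lemma~\ref{low1} applies.

\emph{Lower bound for $\rho>1$.} If $p_1=P$ and $m$ is large, then the first block has at least
$m/2$ elements with probability $1-O(1/m)$. The unsorted sequence begins with so long an increasing
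run with probability at most $1/\lfloor m/2\rfloor!$.

For the last case, let $*$ and $\circ$ be distinct letters of probabilities $P$ and $P'$. Put
$J_g=2^{2^g+1}$, and let $\mathcal A_g$ be the set of the $J_g$ words of length $J_g$ having one
letter $\circ$ and all other letters $*$. Put
\[
 N_g=J_0\cdots J_{g-1}=2^{g-2}J_g,\qquad H_g=J_0+\dots+J_{g-1},\qquad\text{so that}\quad
 H_{g+1}\le2^{3-g}N_g.
\]
Let $G$ be least with $N_G\ge\log n$. Then $2^G\asymp\log\log n$, and
$H_G\le2^{4-G}\log n\le K$ for large $n$. Consider the $N_G$ cells
\[
 *^{K-H_G}u_{G-1}\cdots u_1u_0,\qquad u_g\in\mathcal A_g.
\]
Each has length $y=m2^{-\kappa G}\asymp Q$. List them in order. At most $N_G/N_g$ consecutive pairs
first differ in the factor $u_g$, and such a pair lies in a cylinder of length at most
$ye^{CH_{g+1}}$. For $y\geq1$, the sum in Lemma~\ref{low2} is therefore at most
\[
 N_G\sum_g\frac{\log(3y)+CH_{g+1}}{N_g}\le CN_G\log(3y).
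\]
That lemma gives $d_n(K)\to1$ once $Q$ exceeds a constant depending only on $p$.
\end{proof}

\section{Limit profiles.}\label{sec4}

We begin with $\rho<1$. Regard $\mu$ and $\nu$ as probability measures on $[0,1]$, giving masses
$\mu_u$ and $\nu_u$ to the cylinder $u$ rescaled by $1/n$. Let $X$ and $X'$ be independent with law
$\mu$, and let $\mathcal E$ be the event that their first letters differ. Call $p$
\emph{arithmetic}, with span $\lambda$, if the numbers $\log p_i$ generate a discrete group
$\lambda\mathbb Z$. The use of a renewal equation in the next lemma follows Lau and Wang \cite{lw}.

\begin{lemma}\label{renew}
Let $\eps\to0$. If $p$ is arithmetic, assume that $\log\eps$ converges modulo $\lambda$. Then there
is a locally finite measure $\Lambda$ on $\rr$ such that
\[
 \eps^{\theta-4}\,\E\,G\Bigl(X,\frac{X'-X}\eps\Bigr)\longrightarrow\iint G(s,z)\,\nu(ds)\Lambda(dz)
\]
for all continuous $G$ of compact support on $[0,1]\times\rr$. If $p$ is not arithmetic, then
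\[
 \Lambda(dz)=c_p|z|^{3-\theta}dz,\qquad
 c_p=\frac{\E[\,|X-X'|^{\theta-4};\mathcal E]}{2H},\qquad H=-\sum\nu_i\log p_i.
\]
If $p$ is arithmetic, then $\Lambda$ depends only on $p$ and the limit of $\log\eps$ modulo $\lambda$.
\end{lemma}
\begin{proof}
We have $\mu[0,\eps]\le C\eps^{\log\mu_1/\log p_1}$, and the exponent exceeds $2-\theta/2$ because
$\nu_1<1$. The same holds at the right end. So the probability that $X$ and $X'$ lie on opposite sides
of an endpoint of a given cylinder, within distance $O(\eps)$, is $O(\eps^{4-\theta+c})$.

First let $G$ depend only on $z$. Write $\Lambda_\eps(G)$ for the left side, and $\zeta(\eps)$ for the
part of it coming from $\mathcal E$. Since $\mu_i^2p_i^{\theta-4}=\nu_i$, conditioning on the first
letters and iterating gives
\[
 \Lambda_\eps(G)=\zeta(\eps)+\sum_i\nu_i\Lambda_{\eps/p_i}(G)=\sum_u\nu_u\,\zeta(\eps/p_u).
\]
The function $s\mapsto\zeta(e^{-s})$ is continuous and decays exponentially in both directions. By the
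key renewal theorem \cite[Ch.~XI]{fe}, the sum tends to $H^{-1}\int\zeta(e^{-s})\,ds$ in the
nonarithmetic case, which is the stated formula. In the arithmetic case it tends to
$\lambda H^{-1}\sum_{j\in\mathbb Z}\zeta(e^{s_0+j\lambda})$, where $s_0$ is the limit of $\log\eps$
modulo $\lambda$.

Requiring $X$ to lie in the cylinder $u$ changes $\Lambda_\eps(G)$ to
$\nu_u\Lambda_{\eps/p_u}(G)+o(1)$, and $\Lambda_{\eps/p_u}(G)$ has the same limit as
$\Lambda_\eps(G)$. The general case follows by uniform approximation.
\end{proof}

Let $\cW(G)$, for $G\in C_c((0,1)\times\rr)$, be the centered Gaussian family with covariance
\[
 \langle G,G'\rangle=\iiint G(s,z)\,G'(s,z+h)\,dz\,\Lambda(dh)\,\nu(ds).
\]
Let $\cD_r=\{0<s_1<\dots<s_r<1\}\times\rr^r$. For $(s,z)\in\cD_r$, let $\psi_r(s,z)$ be the density at
$z$ of a standard Brownian bridge sampled at the times $s_1,\dots,s_r$. Define
\begin{equation}\label{eq:Z}
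 Z_\beta=1+\sum_{r\ge1}\beta^r\int_{\cD_r}\psi_r(s,z)\,\cW(ds_1\,dz_1)\cdots\cW(ds_r\,dz_r).
\end{equation}
These are multiple Wiener integrals. An \emph{ordered product} $\prod G_j(s_j,z_j)$, whose factors have
disjoint time supports in increasing order, has integral $\prod\cW(G_j)$. The integral extends by isometry
for the $r$th tensor power of $\langle\cdot,\cdot\rangle$. The proof below shows that this form is
positive semidefinite and that (\ref{eq:Z}) converges in $L^2$. The variable $Z_\beta$ is the normalized
partition function of a Brownian polymer in the random environment $\cW$. For white noise it appears in
\cite{akq}. Passing to the limit term by term in such an expansion is the method of
\cite{akq}\cite{csz}.

\begin{theorem}\label{polymer}
Let $\rho<1$, and let $n,K\to\infty$ with $n^\gamma\phi^{2K}\to12\beta^2$, where $0<\beta<\infty$. If $p$
is arithmetic, assume that $\frac12\log n$ converges modulo $\lambda$. Take $\Lambda$ from
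Lemma~\ref{renew} with $\eps=n^{-1/2}$. Then for uniformly random $w\in\sn$,
\[
 n!\,L_{\co(w^{-1})}(p^K)\longrightarrow Z_\beta\ \text{ in law},\qquad\text{and}\qquad
 d_n(K)\longrightarrow\tfrac12\E|Z_\beta-1|.
\]
\end{theorem}
\begin{proof}
Here $V$ is bounded and $m\to0$. Put $F(t)=2e^{A(n-t)/n}$. By (\ref{eq:kato}), the steps shorter than
$\eta n$ contribute at most $C\eta^{\delta/2}F(t)$ to $(TF)(t)$, and the others at most
$Ce^{-A\eta}F(t)$. Choosing $\eta$ and then $A$ gives $1+TF\le F$, so $\Phi\le F$. Thus $\Phi$ and $\Phi'$
are bounded. By Theorem~\ref{main}, $f$ is bounded in $L^2$, so the second assertion follows from the first.
Moreover, the terms of (\ref{eq:exp}) with $|S|\ge R$ have norm $O(2^{-R})$. For fixed $r$, the terms with
some $v_j\ge3$ have norm $O(m)$ by Lemma~\ref{win}. It remains to treat, for fixed $r$, the terms with
$B_j=\{i_j,i_j+1\}$ for all $j$. Put $s_j=i_j/n$ and $z_j=(t_{a_j}-i_j)/\sqrt n$.

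The terms with $(s,z)$ outside a large compact subset of $\cD_r$ have small norm, uniformly for large $n$.
Indeed, if some $|z_j|>R$, then some gap has $|\sqrt{g_l}-\sqrt{k_l}|\ge R/(4r)$. This gains a factor that
tends to $0$ as $R\to\infty$, by Lemma~\ref{win} or by (\ref{eq:drop}). If all $|z_j|\le R$ and two of
$0,s_1,\dots,s_r,1$ are within a small distance $\eta$, then some gap is shorter than $2\eta n$ and is not
the discarded one. This gains $C\eta^{\delta/2}$ by (\ref{eq:kato}).

On a compact subset of $\cD_r$, Stirling's formula in (\ref{eq:exp}) gives uniformly
\[
 \pr(S,\ba)=(1+o(1))\,\psi_r(s,z)\prod_j\frac{y_{a_j}^2}{2\sqrt n}.
\]
For $\Psi\in C_c(\cD_r)$, define
$f_r[\Psi]=\sum_{i,\ba}\Psi(s,z)\prod_j\chi_{i_j}y_{a_j}^2/(2\sqrt n)$. We claim that these variables
converge jointly in law to $\beta^r\int\Psi\,d\cW^{\otimes r}$.

For $r=1$ we have $f_1[G]=\sum_iG_n(i)\chi_i$, where
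\[
 G_n(i)=\frac1{2\sqrt n}\sum_ay_a^2\,G\Bigl(\frac in,\frac{t_a-i}{\sqrt n}\Bigr).
\]
The measure with mass $y_a^2$ at each $t_a/n$ is obtained from $n^2\phi^K\mu$ by moving points a distance
at most $m/n$. Replace the sum over $i$ by an integral. For $l\in\{-1,0,1\}$ we get
\[
 \sum_iG_n(i)G'_n(i+l)=\frac{n^{7/2}\phi^{2K}}4\,
 \E\int G(X,z)\,G'\bigl(X,z+\sqrt n(X'-X)\bigr)\,dz+o(1).
\]
To justify the error term, note that $n^{7/2}\phi^{2K}=V\eps^{\theta-4}$. The error under the expectation is
uniformly $o(1)$, and it vanishes outside an event $|X-X'|\le C\eps$ of probability $O(\eps^{4-\theta})$. By
Lemma~\ref{renew}, the sum tends to $3\beta^2\langle G,G'\rangle$. The $\chi_i$ are $1$-dependent, with mean
$0$, variance $1$, and $\E\chi_i\chi_{i+1}=-1/3$. So the covariance of $f_1[G]$ and $f_1[G']$ tends to
$\beta^2\langle G,G'\rangle$. For a suitable fixed $\tilde G\ge0$ we have $|G_n(i)|\le\tilde G_n(i')$ whenever
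$|i-i'|\le\sqrt n$. Hence $\max_iG_n(i)^2=O(n^{-1/2})$. The central limit theorem for $1$-dependent arrays
proves the claim for $r=1$.

If $\Psi$ is an ordered product, then $f_r[\Psi]=\prod f_1[G_j]$, and the claim follows. Any
$\Psi\in C_c(\cD_r)$ is a uniform limit of linear combinations of ordered products supported in a fixed compact
subset of $\cD_r$. For kernels $\Psi$ with support in such a set, Lemma~\ref{orth} and the bound
$\sum_i\tilde G_n(i)^2=O(1)$ give $\|f_r[\Psi]\|\le C\sup|\Psi|$ for large $n$. This proves the claim in general.

Finally take $\Psi=\vartheta\psi_r$, with cutoffs $\vartheta\in C_c(\cD_r)$ increasing to $1$. By Fatou's lemma
and Theorem~\ref{main}, $\|\beta^r\int\vartheta\psi_r\,d\cW^{\otimes r}\|\le C4^{-r}$. Since $\psi_r$ and
$\Lambda$ are nonnegative, monotone and dominated convergence show that these integrals converge in $L^2$ as
$\vartheta\uparrow1$, with the same bound. So (\ref{eq:Z}) converges. Letting first $n\to\infty$, then
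$\vartheta\uparrow1$, and then $R\to\infty$ shows that $f\to Z_\beta$ in law.
\end{proof}

\textsc{Note.} For uniform $p$, both $\nu$ and $\Lambda$ are Lebesgue measure. Then
$Z_\beta=e^{\beta N-\beta^2/2}$ with $N$ standard normal, and we recover the profile $\erf(\beta/\sqrt8)$ of
\cite{bd}. For nonarithmetic $p$, the isometry gives
\[
 \E Z_\beta^2=\E\exp\Bigl(\beta^2c_p\int_0^1|B_s-B'_s|^{3-\theta}\,\nu(ds)\Bigr),
\]
with $B$ and $B'$ independent Brownian bridges. The bridges record the fluctuations in the positions of the cold
spots. The model with independent ascents used as a guide in \cite[\S2.1]{se} does not see this effect.

\medskip
Now suppose that $1$ is the only heavy letter. Given $m>0$, divide $[0,\infty)$ into cells as follows. For every
$h$, the interval $[0,mP^{-h})$ consists of cells of lengths $mP^{-h}p_u$, where $u$ runs in lexicographic order
over the words of length $h$. These prescriptions are consistent. Let the counts of a rate one Poisson process in
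the cells cut $\{1,2,\dots\}$ into blocks, and sort $\xi_1,\xi_2,\dots$ within each block. Let $\Gamma(m)$ be the
total variation distance between the laws of the sorted and unsorted infinite sequences.

\begin{theorem}\label{boundary}
Let $\rho>1$, and let $1$ be the only heavy letter. If $n,K\to\infty$ with $nP^K\to m\in(0,\infty)$, then
$d_n(K)\to\Gamma(m)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{double}, $\Phi$ and $\Phi'$ are bounded, so the terms of (\ref{eq:exp}) with $|S|\ge R$ have norm
$O(2^{-R})$. Among the others, those with a nonempty backward chain have norm $o(1)$, by the mirror image of
(\ref{eq:light}). Consider a remaining term that involves an index greater than $R'$, where $R'$ is much larger than
$R$. One of its steps has $k\ge R'/R-1$. That step either has length at least $k/4$, or has
$|\sqrt g-\sqrt k|\ge\sqrt k/2$. By (\ref{eq:kato}) and Lemma~\ref{win}, the norm of these terms tends to $0$ as
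$R'\to\infty$, uniformly in $n$.

Thus for large $R'$, and all large $n$, $f$ is close in $L^2$ to a function of $\xi_1,\dots,\xi_{R'}$. It is then
equally close to its conditional expectation given these variables, which is the density of the first $R'$ terms of
the sorted sequence. The blocks meeting $\{1,\dots,R'\}$ converge in law to those of the Poisson model, so this
density converges in $L^1$. In the Poisson model, the distance between the first $R'$ sorted and unsorted terms
increases to $\Gamma(m)$ as $R'\to\infty$.
\end{proof}

At the critical value $\rho=1$, about $\log n$ scales contribute equally, and the profile becomes Gaussian.

\begin{theorem}\label{gauss}
Let $\rho=1$, and let $1$ be the only heavy letter. If $K=\tau_n+O(1)$, then
\[
 d_n(K)=\erf\bigl(\sigma_n/\sqrt8\bigr)+o(1),\qquad\text{where}\quad
 \sigma_n^2=\frac1{12}\sum_{k\ge0}\Bigl(\sum_ay_a^2\,\pi_{t_a}(k)\Bigr)^2.
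\]
\end{theorem}
\begin{proof}
Here $KV\asymp1$ and $m\to0$, and $\sigma_n$ is bounded by (\ref{eq:kato}). Fix an integer $L$. For $1\le j\le L$, let
\emph{class} $j$ consist of the scales in $[n^{(j-1)/L},n^{j/L})$, and put the remaining scales in class $L$. Let $T_j$
be the restriction of $T$ to class $j$. By (\ref{eq:kato}), $T_j1\le C/\sqrt L$ for large $n$. We claim that uniformly
in $t$,
\begin{equation}\label{eq:break}
 T_jT_{j'}1=o(1)\qquad\text{if }j'\le j-2.
\end{equation}
Put $s=n^{j'/L}$, and call $u\in\cU(s)$ exceptional if $V_u>V/K^2$. Such a word has $O(\log K)$ letters other than $1$,
so there are $n^{o(1)}$ exceptional words. Extending a word does not increase $V_u$. Hence (\ref{eq:kato}) gives
$(T_{j'}1)(t)^2\le CV/K$, unless $t$ is within $4s$ of an exceptional cylinder. The cells $b$ for which $t_b^+$ is that
close lie in $n^{o(1)}$ cylinders of $\cU(s)$. By Lemma~\ref{scale}, the steps of class $j$ into any one of these
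cylinders have squared norm at most $Cn^{-(\theta-3)/(2L)}$. As $\theta>3$, this proves (\ref{eq:break}).

Next we show that $\Phi$ is bounded. By sublinearity, $\Phi\le\sum_r\sum_{j_1,\dots,j_r}T_{j_1}\cdots T_{j_r}1$. Call a
pair with $j_{i+1}\le j_i-2$ a drop. If there is no drop, then $j_i+2i$ is strictly increasing, so there are at most
$2^{L+2r}$ such sequences of length $r$. For a large fixed $L$, the number $G=\sum_r2^{L+2r}(C/\sqrt L)^r$ is finite.
Splitting an arbitrary sequence at successive disjoint drops and using (\ref{eq:break}), we get
$\Phi\le G/(1-o(1))$. The same holds for $\Phi'$. From now on $L$ is again arbitrary, and $C$ does not depend on it.

Fix $0<\eta<1/(2L)$. Let \emph{zone} $j$ consist of the cells with $n^{(j-1)/L+\eta}\le t_b\le n^{j/L-\eta}$. Let $f^*$
be the density obtained by sorting only the blocks of cells in the zones. Then $f-f^*$ is the sum of the terms of
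(\ref{eq:exp}) that use a cell outside the zones. Those with $|S|\ge R$ have norm $O(2^{-R})$. The other terms with a
nonempty backward chain have norm $o(1)$, since $(T'1)(0)^2\le CV$ by (\ref{eq:end}). In any remaining term, a forward
chain of fewer than $R$ steps reaches a position $t_b$ outside the zones. One of its steps then has length between
$t_b/R-m$ and $t_b$. This confines the step to a set of $O(L\eta K)$ scales, for large $n$. By (\ref{eq:kato}),
\[
 \lim_{\eta\to0}\ \limsup_{n\to\infty}\|f-f^*\|=0.
\]

The blocks of zone $j$ are determined by the number of points left of the zone and the counts in its cells. These data are
asymptotically independent for different $j$, in total variation, and distributed as for a rate one Poisson process. Indeed,
all the zones lie in an interval of length $o(n)$, where the Poisson approximation holds in total variation. Moreover, the
number of points between zones $j$ and $j+1$ is then an independent Poisson variable. Its standard deviation is of larger
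order than that of the number of points up to the end of zone $j$. Also, with probability $1-o(1)$, the blocks of zone $j$
lie in the \emph{range} $(n^{(j-1)/L},n^{j/L}]$. Therefore $f^*$ is within $o(1)$ in $L^1$ of a product $\prod_jf^{(j)}$ of
independent factors. Here $f^{(j)}$ is the density obtained by sorting those Poisson blocks of zone $j$ that lie in its range.

Expand $f^{(j)}$ as in (\ref{eq:exp}); now only forward chains occur. We get $f^{(j)}=1+Y_j+E_j$, where
\[
 Y_j=\sum_i\eta_j(i)\chi_i,\qquad \eta_j(i)=\sum_{b\text{ in zone }j}\pi_{t_b}(i-1)\,\pi_{y_b}(2),
\]
and $\{i,i+1\}$ runs over the pairs in the range. Both $Y_j$ and $E_j$ have mean $0$. The first step of a chain has class $j$,
and a second step has class at most $j$. So (\ref{eq:break}), Lemma~\ref{win}, and the bound on $\Phi$ give
$\|Y_j\|\le C/\sqrt L$ and $\|E_j\|\le C/L$ for large $n$. Expanding over nonempty subsets $J$ of $\{1,\dots,L\}$ into
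orthogonal terms, we find
\[
 \Bigl\|\prod_jf^{(j)}-\prod_j(1+Y_j)\Bigr\|^2\le\sum_J\frac{|J|^2}L\Bigl(\frac CL\Bigr)^{|J|}\le\frac{C'}L.
\]

With $s=n^\eta$, the sequence $\eta_j$ is the convolution of $\pi_s$ with a sequence of bounded $\ell^2$ norm, and
$\sum_k|\pi_s(k)-\pi_s(k-1)|\to0$. Hence $\sum_i(\eta_j(i+1)-\eta_j(i))^2\to0$, and so $\max_i\eta_j(i)\to0$. By
Lemma~\ref{win}, $\eta_j$ has $\ell^2$ norm $o(1)$ outside its range. Thus the independent variables $Y_j$ are asymptotically
normal, with variances $\frac13\sum_i\eta_j(i)^2+o(1)$. By (\ref{eq:kato}) these variances add up to
$\sigma_n^2+O(\sqrt{L\eta})+o(1)$, and each is at most $C/L$.

Pass to a subsequence on which $\sigma_n\to\sigma$. Let $n\to\infty$, then $\eta\to0$, and then $L\to\infty$. The products
$\prod(1+Y_j)$ stay bounded in $L^2$ and converge in law to $e^{\sigma N-\sigma^2/2}$, with $N$ standard normal. Finally,
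$\frac12\E|e^{\sigma N-\sigma^2/2}-1|=\erf(\sigma/\sqrt8)$.
\end{proof}

A shuffle with two packets is either uniform or, after reversal, has $1$ as its only heavy letter. So
Theorems~\ref{polymer}, \ref{boundary}, and~\ref{gauss} give the profile of every such shuffle. Numerically, $\rho=1$ at
$P\approx0.72$ \cite{se}.

For $q\ge3$ and $\rho\ge1$, we have not found the profile when the largest entry of $p$ is repeated or is interior, although
Theorem~\ref{window} still locates the fall to within $O(1)$ steps. When $\rho>1$ and $p$ is not end-heavy, that theorem shows
that the entire fall from $1-o(1)$ to $o(1)$ takes a bounded number of shuffles. It would be interesting to know whether
$d_n(K)$ can then stay away from both $0$ and $1$ for more than one value of $K$.

\end{document}
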